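# Ado's theorem has no polynomial bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct nilpotent Lie algebras of dimension $n$ over $\mathbb Q$ whose faithful representations all have dimension at least $n^{\lfloor\log_2 n\rfloor/200}$. Previously no superlinear lower bound was known. More precisely, Birkhoff's upper bound of about $n^c$ for nilpotency class $c$ is optimal up to a constant factor in the exponent, for all $c\le\log_2 n$. We deduce superpolynomial lower bounds for torsion-free nilpotent groups of Hirsch length $n$. We also obtain them for groups of order $p^n$ and exponent $p$, for all large $p$ and over all fields at once.

## 1. Introduction

For a finite group $G$ and a field $K$, let $m_K(G)$ be the least $D$ such that $G$ embeds in $\mathrm{GL}_D(K)$. Bardestani, Mallahi-Karai and Salmasian [1] computed $m_{\mathbb C}$ for Heisenberg and unitriangular groups over truncated valuation rings. They later treated general families of $p$-groups by the orbit method [2, 3].

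The basic question behind this work is how large the matrices must be in order to represent a nilpotent group of a given size. A nonabelian $p$-group needs dimension at least $p$ in characteristic different from $p$. So for groups of order $p^n$ and exponent $p$, with $p$ large, the smallest faithful representations occur in characteristic $p$. There the question becomes the quantitative form of Ado's theorem.

Let $\mu(\mathfrak g)$ be the least dimension of a faithful representation of a Lie algebra $\mathfrak g$. Fix a field of characteristic zero. Let $\mu(n,c)$ be the maximum of $\mu(\mathfrak g)$ over nilpotent Lie algebras of dimension $n$ and class at most $c$.

**Previous results.** Birkhoff [5] proved $\mu(n,c)\le 1+n+\dots+n^c$, and de Graaf [12] improved this to $\binom{n+c}{c}$. Burde [7] proved $\mu(n,c)\le 3\cdot 2^n/\sqrt n$ for all $c$. See [9, 19] for refinements and for general Lie algebras.

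Milnor's question on affine structures [18] suggested that $\mu(\mathfrak g)\le n+1$. Benoist [4], Burde and Grunewald [8], and Burde [6] refuted this with examples of dimension 11 and 10 satisfying $\mu(\mathfrak g)\ge n+2$. Cagliero and Rojas [11, §1] record that neither a superlinear lower bound nor a polynomial upper bound was known, even for arbitrary Lie algebras, and that the evidence pointed to a linear upper bound.

**New results.** We show that no polynomial bound exists.

**Theorem A.** *For all integers $n,c$ with $1\le c\le\log_2 n$,*
$$n^{c/200}\le\mu(n,c)\le (n+1)^c .$$
*In particular, there are nilpotent Lie algebras of dimension $n$, defined over $\mathbb Q$, with $\mu(\mathfrak g)\ge n^{\lfloor \log_2 n\rfloor/200}$.*

The upper bound is Birkhoff's. We have not optimized the constant 200.

**Theorem B.** *Let $n,c$ be integers with $100\le c\le\log_2 n$.*

1. *There is a finitely generated torsion-free nilpotent group of Hirsch length $n$ and class at most $c$ whose faithful representations in characteristic zero all have dimension at least $n^{c/200}$.*
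2. *For every sufficiently large prime $p$, there is a group $G$ of order $p^n$, exponent $p$ and class at most $c$ such that $m_K(G)\ge n^{c/200}$ for every field $K$.*

Part 2 is also sharp up to the constant in the exponent. By Jennings [13], every group of order $p^n$, exponent $p$ and class at most $c$ has $m_{\mathbb F_p}(G)\le\binom{n+c}{c}$.

Both theorems come from one explicit family.

**Theorem C.** *For all integers $k\ge2$ and $L\ge1$ there is a nilpotent Lie algebra $\mathfrak g$ over $\mathbb Q$, of class at most $10k$ and dimension at most $2^{10k}L^2$, with a central element $z\neq0$ having the following property. Every representation of $\mathfrak g$ over a field of characteristic zero in which $z$ acts nontrivially has dimension at least $L^{k/2}$.*

If the characteristic is allowed to grow, the method gives a stronger bound.

**Theorem D.** *For every prime $p\ge5$ there is a nilpotent Lie algebra over $\mathbb F_p$ of dimension at most $9p^3$ whose faithful representations, over any extension of $\mathbb F_p$, have dimension at least $2^{(p-1)/2}$.*

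Section 5, which is independent of the rest, gives a short counterexample to the polynomiality conjecture for $m_{\mathbb C}$ stated in [3].

**Method.** As in [1], we use matrices over a local ring, and Heisenberg subalgebras force the dimension to be large. One Heisenberg subalgebra gives at most a linear bound. We arrange that $k$ commuting Heisenberg subalgebras must act simultaneously: in the enveloping algebra, $z$ lies in the ideal generated by $k$-fold products of their central elements (Proposition 2.2). This identity requires a suitable cyclic cycle of the ring. In Section 3 we find one in a truncated quantum torus of dimension $2^{O(k)}$.

Several tools are borrowed. The central extension is the one studied by Kassel and Loday [14]. Step 3 in the proof of Proposition 2.2 is the Chern–Simons computation in Quillen's cochain formalism [20]. The choice of ring was suggested by Burghelea's computation [10] of the cyclic homology of group rings, applied to Heisenberg groups. The form $\Omega$ in Lemma 3.3 is Kontsevich's form for the Euler class of a bundle of polygons [16].

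## 2. A criterion for large representations

Fix integers $k\ge2$ and $L\ge1$, and a field $F$ in which $(2k)!\neq0$. Let $N$ be a finite-dimensional associative $F$-algebra without unit. Let $\varphi:N\times N\to F$ be a *cyclic cocycle*, that is, a bilinear form satisfying
$$\varphi(a,b)=-\varphi(b,a),\qquad \varphi(ab,c)+\varphi(bc,a)+\varphi(ca,b)=0. \tag{1}$$
Adjoin a unit and put $\varphi(1,\cdot)=\varphi(\cdot,1)=0$. Then (1) still holds on $F\oplus N$.

Let $m=k(L+2)$. Write $E_{ij}(a)$ for the $m\times m$ matrix with $a$ in position $(i,j)$ and zeros elsewhere. Consider the associative algebra
$$\mathfrak A=M_m(N)\oplus\operatorname{span}\{E_{ij}(1): i\le 2k<j\}.$$
The form $(X,Y)\mapsto\sum_{i,j}\varphi(X_{ij},Y_{ji})$ satisfies (1) on $\mathfrak A$, so it is a 2-cocycle for the commutator bracket. Let $\mathfrak g=\mathfrak g_{k,L}(N,\varphi)=\mathfrak A\oplus Fz$ be the resulting central extension:
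$$[E_{ij}(a),E_{pq}(b)]=\delta_{jp}E_{iq}(ab)-\delta_{iq}E_{pj}(ba)+\delta_{jp}\delta_{iq}\,\varphi(a,b)\,z. \tag{2}$$

The product of any two of the scalar matrices $E_{ij}(1)\in\mathfrak A$ is zero. Hence $N^T=0$ implies $\mathfrak A^{2T}=0$. In that case
$$\mathfrak g\text{ is nilpotent of class at most }2T,\qquad \dim\mathfrak g\le m^2(\dim N+1). \tag{3}$$

A *$k$-witness* for $(N,\varphi)$ is a tensor $Z=\sum a_1\otimes\dots\otimes a_{2k}\in N^{\otimes 2k}$ with the following three properties. We suppress the summation index of $Z$.

* **(W1)** $\sum a_2\otimes\dots\otimes a_{2k}\otimes a_1=-Z$.
* **(W2)** $\sum\sum_{i=1}^{2k-1}(-1)^i\,a_1\otimes\dots\otimes a_ia_{i+1}\otimes\dots\otimes a_{2k}=0$.
* **(W3)** $\Phi(Z):=\sum\varphi(a_1,\,a_2\cdots a_{2k})\ne0$.

**Theorem 2.1.** *Suppose $(N,\varphi)$ has a $k$-witness. Let $\rho:\mathfrak g\to\mathfrak{gl}(V)$ be a representation over an extension field of $F$, with $\rho(z)\neq0$. Then $\dim V\ge L^{k/2}$.*

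In the rest of this section, products of elements of $\mathfrak g$ are taken in the enveloping algebra $U(\mathfrak g)$.

**Proposition 2.2.** *Let $Z$ satisfy (W1) and (W2). For an ordering $\mathbf i=(i_0,\dots,i_{2k-1})$ of $\{1,\dots,2k\}$, put $i_{2k}=i_0$ and $e_j=E_{i_{j-1}i_j}(a_j)$. Then*
$$\frac1{(2k)!}\sum_{\mathbf i}\sum\,(e_2e_4\cdots e_{2k})(e_1e_3\cdots e_{2k-1})=(-1)^k\binom{2k}{k}^{-1}\Phi(Z)\,z .$$

*Proof.* Let $R=\bigoplus_{q\ge1}N^{\otimes q}$ be the tensor algebra, with its product denoted by a vertical bar. Let $\pi:R\to N$ be the homomorphism $a_1|\cdots|a_q\mapsto a_1\cdots a_q$.

Take a word $w=a_1|\cdots|a_q$ with $q\le 2k$. Label the vertices $0,\dots,q-1$ of a $q$-gon by distinct indices $i_0,\dots,i_{q-1}\in\{1,\dots,2k\}$, and put $i_q=i_0$. For $0\le j<l\le q$ put
$$e_{j,l}=E_{i_ji_l}(a_{j+1}\cdots a_l),\qquad e_l=e_{l-1,l}.$$
Define
$$\alpha_{\mathbf i}(w)=\sum_{j=1}^{q}e_{j+1}e_{j+2}\cdots e_q\;e_{0,j}\ \in U(\mathfrak g). \tag{4}$$
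Let $\alpha(w)$ be the average of $\alpha_{\mathbf i}(w)$ over all labellings. This defines a linear map $\alpha$ on the span of the words of length at most $2k$.

*Step 1: rotating a word.* We claim that for $2\le q\le 2k$,
$$\alpha(a_1|a_2|\cdots|a_q)-\alpha(a_2|\cdots|a_q|a_1)=-\varphi(a_1,\,a_2\cdots a_q)\,z. \tag{5}$$

Fix a labelling. Put $W_j=e_{j+1}\cdots e_q$, with $W_q=1$, and put $e'=E_{i_1i_1}(a_2\cdots a_qa_1)$. For the rotated word with the rotated labelling, expression (4) equals
$$\sum_{j=2}^qW_j\,e_1\,e_{1,j}+e'.$$

Let $Q_j=e_{1,j}W_je_1$ for $2\le j\le q$. If $j<q$, then (2) gives
$$[e_{1,j},e_{j+1}]=e_{1,j+1},\qquad [e_{1,j},e_l]=0\quad (j+2\le l\le q),\qquad [e_{1,j},e_1]=-e_{0,j}.$$
Moving $e_{1,j}$ to the right, we obtain
$$Q_j=Q_{j+1}+W_j(e_1e_{1,j}-e_{0,j})\qquad(2\le j<q).$$
For $j=q$, formula (2) gives
$$Q_q=(e_1e_{1,q}-e_{0,q})+e'+\varphi(a_2\cdots a_q,\,a_1)\,z.$$
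Add these equations and use $Q_2=W_1e_{0,1}$. The result is
$$\sum_{j=1}^qW_je_{0,j}=\sum_{j=2}^qW_je_1e_{1,j}+e'-\varphi(a_1,\,a_2\cdots a_q)\,z.$$
Averaging over labellings proves (5).

*Step 2: a product of $k$ relations.* Put $C(a,b)=a|b-ab\in R$. We claim that
$$\alpha\big(C(a_1,a_2)|\cdots|C(a_{2k-1},a_{2k})\big)=\frac1{(2k)!}\sum_{\mathbf i}(e_2e_4\cdots e_{2k})(e_1e_3\cdots e_{2k-1}). \tag{6}$$

Expand the product on the left. Each resulting word corresponds to deleting a set of odd vertices from the $2k$-gon, with a sign $-1$ for each deletion. We may compute $\alpha$ of this word by averaging over labellings of the whole $2k$-gon and using the labels of the surviving vertices.

Fix such a labelling. The summands of (4) are indexed by the surviving vertices $j\in\{1,\dots,2k\}$. A summand with $j\ge2$ does not depend on whether vertex 1 was deleted, so these summands cancel in pairs. The summands with $j=1$ add up to
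$$e_2\,(e_3e_4-e_{2,4})\cdots(e_{2k-1}e_{2k}-e_{2k-2,2k})\,e_1=e_2\,(e_4e_3)\cdots(e_{2k}e_{2k-1})\,e_1 .$$
Elements $e_j$ belonging to disjoint edges of the polygon commute. So this product equals $(e_2e_4\cdots e_{2k})(e_1e_3\cdots e_{2k-1})$, which proves (6).

*Step 3: transgression.* Consider the graded algebra $\bigoplus_{q\ge1}\operatorname{Hom}(N^{\otimes q},R)$. For $f$ of degree $q$ and $g$ of degree $q'$, its product and differential are
$$(fg)(a_1,\dots,a_{q+q'})=f(a_1,\dots,a_q)\,|\,g(a_{q+1},\dots,a_{q+q'}),$$
$$(\delta f)(a_1,\dots,a_{q+1})=\sum_{i=1}^q(-1)^if(a_1,\dots,a_ia_{i+1},\dots,a_{q+1}).$$
Then $\delta$ is a graded derivation and $\delta^2=0$.

Let $\kappa:N\to R$ be the inclusion of one-letter words. For an indeterminate $s$, put
$$C_s=s\,\delta\kappa+s^2\kappa^2,\qquad \nabla_s=\delta+s[\kappa,\cdot\,],$$
where the bracket is the graded commutator. Direct computation gives $C_1=C$, $\nabla_sC_s=0$ and $\frac{d}{ds}C_s=\nabla_s\kappa$. Therefore
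$$\frac{d}{ds}C_s^k=\nabla_sM_s=\delta M_s+s(\kappa M_s+M_s\kappa),\qquad M_s=\sum_{i=0}^{k-1}C_s^i\,\kappa\,C_s^{k-1-i}.$$

Evaluate this on $Z$. By (W2), $(\delta M_s)(Z)=0$. By (W1),
$$(\kappa M_s+M_s\kappa)(Z)=\sum\big(a_1|M_s(a_2,\dots,a_{2k})-M_s(a_2,\dots,a_{2k})|a_1\big).$$
Since $\pi C_s(a,b)=(s^2-s)ab$, we have
$$\pi M_s(a_2,\dots,a_{2k})=k(s^2-s)^{k-1}a_2\cdots a_{2k}.$$
Applying $\alpha$ and using (5), we get
$$\frac d{ds}\,\alpha\big(C_s^k(Z)\big)=-k\,s\,(s^2-s)^{k-1}\,\Phi(Z)\,z .$$

The polynomial $\alpha(C_s^k(Z))$ has degree at most $2k$ and vanishes at $s=0$. Since $(2k)!\ne0$ in $F$, we may integrate formally from 0 to 1. This gives
$$\alpha\big(C^k(Z)\big)=(-1)^k\frac{k!\,k!}{(2k)!}\,\Phi(Z)\,z .$$
Together with (6), this proves the proposition. ∎

*Proof of Theorem 2.1.* By Proposition 2.2 and (W3), some labelling and some summand of $Z$ satisfy
$$\rho(e_1e_3\cdots e_{2k-1})\ne0 .$$
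Write $e_{2l-1}=E_{p_lq_l}(b_l)$. The indices $p_1,q_1,\dots,p_k,q_k$ are distinct and at most $2k$.

Partition $\{2k+1,\dots,m\}$ into sets $J_1,\dots,J_k$ of size $L$. For $j\in J_l$ put
$$X_j=E_{p_lj}(1),\qquad Y_j=E_{jq_l}(b_l).$$
By (2), $[X_j,Y_{j'}]=\delta_{jj'}e_{2l-1}$, and $X_j$ commutes with all of $e_1,e_3,\dots,e_{2k-1}$. For $\mathbf j,\mathbf j'\in J_1\times\dots\times J_k$, the Leibniz rule gives
$$\operatorname{ad}X_{j_1}\cdots\operatorname{ad}X_{j_k}\,(Y_{j'_1}\cdots Y_{j'_k})=\delta_{\mathbf j\mathbf j'}\;e_1e_3\cdots e_{2k-1}.$$
Hence the $L^k$ operators $\rho(Y_{j_1}\cdots Y_{j_k})$ are linearly independent in $\operatorname{End}V$. So $(\dim V)^2\ge L^k$. ∎

## 3. A small nilpotent algebra with a witness

**Theorem 3.1.** *For every $k\ge2$ there is a $\mathbb Q$-algebra $N$ with $N^{5k-3}=0$ and $\dim N+1\le2^{9k-5}$, together with a cyclic cocycle $\varphi$ that has a $k$-witness.*

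### 3.1. The algebra

Put
$$r=k-1,\qquad \nu=2r+1=2k-1,\qquad T=2\nu+r=5k-3.$$
For $u=(u^1,\dots,u^\nu)$ and $v$ in $\mathbb Z^\nu$, put
$$\|u\|=\sum_i|u^i|,\qquad \beta(u,v)=\sum_{i=1}^r\big(u^{2i-1}v^{2i}-u^{2i}v^{2i-1}\big),\qquad \theta(u)=u^\nu .$$

The *quantum torus* is the space $\mathbb Q[x_1^{\pm1},\dots,x_\nu^{\pm1}][[\hbar]]$, with $\hbar$ central and with product
$$x^u\cdot x^v=e^{\hbar\beta(u,v)}x^{u+v}.$$
The monomial $\hbar^tx^u$ has *weight* $t$ and *multidegree* $u$. For $j\ge0$, let $\tau_j$ extract the coefficient of $\hbar^jx^0$. Each $\tau_j$ is a trace. The map $\partial(\hbar^tx^u)=\theta(u)\hbar^tx^u$ is a derivation, and $\tau_j\circ\partial=0$. The map $\iota(\hbar^tx^u)=\hbar^tx^{-u}$ is an automorphism.

Let $A_j$ consist of the series involving only monomials with $t\ge\max(j,\|u\|)$. Then $A_iA_j\subseteq A_{i+j}$. Define
$$N=A_1/A_T,\qquad \varphi(a,b)=\tau_T(\partial a\cdot b).$$
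The form $\varphi$ is well defined because $\tau_T(A_{T+1})=0$. It satisfies (1) because $\tau_T$ is a trace and $\tau_T\partial(ab)=\tau_T\partial(abc)=0$. Clearly $N^T=0$.

We also need the commutative graded ring
$$B=\operatorname{span}\{\hbar^tx^u:t\ge\|u\|\}\subset\mathbb Q[\hbar,x_1^{\pm1},\dots,x_\nu^{\pm1}],$$
with the ordinary product. Put $\xi_i^\pm=\hbar x_i^{\pm1}$. Then
$$B\cong\mathbb Q[\hbar,\xi_1^+,\xi_1^-,\dots,\xi_\nu^+,\xi_\nu^-]\big/\big(\xi_i^+\xi_i^--\hbar^2:1\le i\le\nu\big). \tag{7}$$
Indeed, the monomials divisible by no $\xi_i^+\xi_i^-$ span the right side and map bijectively to the monomial basis of $B$.

The number $\dim N+1$ is the dimension of the part of $B$ of weight less than $T$. Since $B$ has $2\nu+1$ generators of weight one,
$$\dim N+1\le\binom{2\nu+T}{2\nu+1}\le 2^{2\nu+T}=2^{9k-5}.$$

It remains to construct a witness. We build a cycle for the commutative product, deform it, and then evaluate $\Phi$ on it.

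### 3.2. A cycle

A *chain of degree $j$* is a formal series $y=\sum_{t\ge0} y_t$. Here $y_t$ is a finite linear combination of tensors
$$\hbar^{t_0}x^{u_0}\otimes\dots\otimes\hbar^{t_j}x^{u_j},\qquad \sum u_i=0,\quad\sum t_i=t,$$
taken modulo the relation $a_0\otimes\dots\otimes a_j=(-1)^j\,a_j\otimes a_0\otimes\dots\otimes a_{j-1}$. The boundary is that of Connes' complex for the quantum torus:
$$b(a_0\otimes\dots\otimes a_j)=\sum_{i=0}^{j-1}(-1)^i\,a_0\otimes\dots\otimes a_ia_{i+1}\otimes\dots\otimes a_j+(-1)^ja_ja_0\otimes a_1\otimes\dots\otimes a_{j-1}.$$

Call a chain *admissible* if all its tensor factors lie in $A_1$. Admissible chains form a subcomplex. Write $b=b_0+b_1+\cdots$, where $b_i$ raises the weight by $i$. Then $b_0$ is the boundary for the commutative product.

The admissible chains of weight $t>0$, with boundary $b_0$, have homology $HC_j(B)_{0,t}$. This denotes the part of the cyclic homology of $B$ of multidegree $0$ and weight $t$. Here we use that, in characteristic zero, Connes' complex of the augmentation ideal computes reduced cyclic homology [17, §2.2].

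**Lemma 3.2.** *The involution $\iota$ acts trivially on $HC_{\nu-1}(B)_{0,t}$ for all $t\ge2\nu$.*

*Proof.* The quadrics in (7) have pairwise coprime leading terms $\xi_i^+\xi_i^-$, so they form a regular sequence. By Tate's resolution [21], a complete intersection of quadrics is Koszul. That is, $K_j=\operatorname{Tor}_j^B(\mathbb Q,\mathbb Q)$ is concentrated in weight $j$. The bar complex then shows that every multidegree $u$ occurring in $K_j$ has $\|u\|\le j$.

The minimal free bimodule resolution of $B$ has terms $B\otimes K_j\otimes B$. So the Hochschild homology $HH_j(B,B/\hbar B)$ is a subquotient of $K_j\otimes B/\hbar B$. The ring $B/\hbar B$ has basis $\hbar^{\|u\|}x^u$. Hence
$$HH_j(B,B/\hbar B)_{0,t}=0\qquad\text{for }t>2j .$$

Apply the long exact sequence of $0\to B\xrightarrow{\hbar}B\to B/\hbar B\to0$. It shows that multiplication by $\hbar$ is an isomorphism $HH_j(B)_{0,t}\to HH_j(B)_{0,t+1}$ for $t\ge2j+2$. Hochschild homology commutes with localization [17, §1.1], so
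$$HH_j(B)_{0,t}\cong HH_j(B[\hbar^{-1}])_{0,t}\qquad(t\ge 2j+2).$$

The ring $B[\hbar^{-1}]$ is the Laurent polynomial ring in $\hbar,x_1,\dots,x_\nu$. By the Hochschild–Kostant–Rosenberg theorem [17, §3.4], its $HH_j$ is its module of differential $j$-forms. Let $E$ be the $\mathbb Q$-span of the forms $dx_i/x_i$, on which $\iota$ acts by $-1$. For $t\ge2j+2$ we obtain isomorphisms of $\iota$-modules
$$HH_j(B)_{0,t}\cong\hbar^t\,\Lambda^j\big(E\oplus\mathbb Q\,d\hbar/\hbar\big)\cong\Lambda^jE\oplus\Lambda^{j-1}E .$$

For a graded algebra in characteristic zero, Connes' exact sequence breaks up in positive weight into short exact sequences [17, Theorem 4.1.13]:
$$0\to HC_{j-1}(B)_{0,t}\to HH_j(B)_{0,t}\to HC_j(B)_{0,t}\to0 .$$
Fix $t\ge2\nu$. Induction on $j$ gives $HC_j(B)_{0,t}\cong\Lambda^jE$ as $\iota$-modules for all $j\le\nu-1$. Since $\nu-1$ is even, the lemma follows. ∎

Now put
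$$y^\circ=\sum_{\omega\in S_\nu}\operatorname{sgn}(\omega)\;\hbar^\nu x^{(-1,\dots,-1)}\otimes\xi^+_{\omega(1)}\otimes\dots\otimes\xi^+_{\omega(\nu)},\qquad y_{2\nu}=\tfrac12(y^\circ-\iota y^\circ).$$
These are admissible chains of degree $\nu$ and weight $2\nu$. Since $B$ is commutative and $y^\circ$ is antisymmetric in its last $\nu$ factors, $b_0y^\circ=0$. Thus $b_0y_{2\nu}=0$ and $\iota y_{2\nu}=-y_{2\nu}$.

We extend $y_{2\nu}$ to an admissible chain
$$y=y_{2\nu}+y_{2\nu+1}+\cdots\qquad\text{with}\qquad by=0,\quad \iota y=-y. \tag{8}$$
Suppose $y_{2\nu},\dots,y_{t-1}$ have been chosen, each negated by $\iota$, so that $b(y_{2\nu}+\dots+y_{t-1})$ has no terms of weight less than $t$. Let $o_t$ be its part of weight $t$. Then $b_0o_t=0$, since $b^2=0$, and $\iota o_t=-o_t$.

By Lemma 3.2, the class of $o_t$ is also fixed by $\iota$, so it is zero. Choose an admissible $y_t$ of weight $t$ with $b_0y_t=-o_t$, and replace it by $\frac12(y_t-\iota y_t)$. This continues the induction and proves (8).

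### 3.3. An identity on the Heisenberg group

Let $H=\mathbb Z^\nu\times\mathbb Q$, with product
$$(u,h)(u',h')=(u+u',\,h+h'+\beta(u,u')).$$
The map $(u,h)\mapsto e^{h\hbar}x^u$ into the quantum torus is multiplicative.

A *loop of degree $j$* is a tuple $\gamma=(\gamma_0,\dots,\gamma_j)$ of elements $\gamma_i=(u_i,h_i)\in H$ with $\sum u_i=0$. Its product $\gamma_0\cdots\gamma_j$ is a central element, which we write as $(0,\ell(\gamma))$.

A *polynomial cochain of degree $j$* is a $\mathbb Q$-valued function $P$ on these loops with two properties:

* For fixed $u_0,\dots,u_j$, it is a polynomial in $h_0,\dots,h_j$, of degree bounded independently of the $u_i$.
* It satisfies $P(\gamma_1,\dots,\gamma_j,\gamma_0)=(-1)^jP(\gamma_0,\dots,\gamma_j)$.

Its coboundary $bP$ is the alternating sum of its values on the faces of a loop, as in the formula for $b$. In degree $\nu$ we have two polynomial cochains that do not depend on the $h_i$:
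$$\sigma(\gamma)=\sum_{i=0}^\nu(-1)^i\theta(u_i),\qquad \operatorname{vol}(\gamma)=\det(u_1,\dots,u_\nu).$$

**Lemma 3.3.** *There is a polynomial cochain $P$ of degree $\nu-1$ with*
$$\ell^{\,r}\sigma-(-2)^k\operatorname{vol}=bP .$$

*Proof.* Fix a number $\ell$ and points $p_i=(v_i,w_i)\in H$ for $0\le i\le j$. On the simplex $\Delta^j$, with barycentric coordinates $s_0,\dots,s_j$, put $v=\sum s_iv_i$ and $w=\sum s_iw_i$. Define the differential forms
$$\Theta=dv^\nu,\qquad \Xi=2\sum_{i=1}^rdv^{2i-1}\wedge dv^{2i},\qquad\Omega=\sum_{i<l}ds_i\wedge ds_l,$$
$$\eta=dw-\beta(v,dv)+\ell\sum_{i<l}s_l\,ds_i .$$
The first three are closed, and $d\eta=-\Xi-\ell\Omega$.

The forms $\Theta$, $\Xi$ and $\eta$, and hence also $\ell\Omega$, have the following properties.

1. Restricting them to the face $s_i=0$ gives the forms for the sequence with $p_i$ deleted.
2. They are unchanged if all $p_i$ are multiplied on the left by the same element $(a,h)$. Indeed, $dw$ and $\beta(v,dv)$ both increase by $\beta(a,dv)$.
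3. They are unchanged if $(p_0,\dots,p_j)$ is replaced by $(p_1,\dots,p_j,(0,\ell)p_0)$, with coordinates $(s_1,\dots,s_j,s_0)$. Indeed, $dw$ increases by $\ell\,ds_0$, while $\sum_{i<l}s_l\,ds_i$ changes by $-(1-s_0)\,ds_0-s_0\,ds_0=-ds_0$.

To a loop $\gamma$ attach the points $p_i=\gamma_0\cdots\gamma_i$ and the number $\ell=\ell(\gamma)$. The $i$th face of $\gamma$ corresponds to deleting $p_i$, up to a left translation in the case of the last face. Rotating $\gamma$ corresponds to the operation in property 3, followed by a left translation. Faces and rotations preserve $\ell$.

For loops of degree $\nu-1$, define
$$P_0(\gamma)=\int_{\Delta^{\nu-1}}\Theta\wedge\eta\wedge\sum_{a=0}^{r-1}(\ell\Omega)^a\wedge(-\Xi)^{r-1-a}.$$
By properties 2 and 3, $P_0$ is a polynomial cochain. By properties 1 and 2 and Stokes' theorem,
$$bP_0=\int_{\Delta^\nu}\Theta\wedge\big((\ell\Omega)^r-(-\Xi)^r\big). \tag{9}$$

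We compute the two terms, orienting $\Delta^\nu$ by $ds_1\wedge\dots\wedge ds_\nu$. Note that $v_i-v_0=u_1+\dots+u_i$. First, $\Theta\wedge\Xi^r=2^rr!\,dv^1\wedge\dots\wedge dv^\nu$, so
$$\int_{\Delta^\nu}\Theta\wedge\Xi^r=\frac{2^rr!}{\nu!}\operatorname{vol}(\gamma).$$

Second, eliminating $s_0$ gives $\Omega=\sum_{1\le i<l\le\nu}ds_i\wedge ds_l$. A skew matrix of even size whose entries above the diagonal all equal 1 has Pfaffian 1. Therefore
$$\Omega^r=r!\sum_{i=1}^\nu ds_1\wedge\dots\wedge\widehat{ds_i}\wedge\dots\wedge ds_\nu .$$
It follows that
$$\int_{\Delta^\nu}\Theta\wedge\Omega^r=\frac{r!}{\nu!}\sum_{i=1}^\nu(-1)^{i-1}\theta(v_i-v_0)=\frac{r!}{\nu!}\,\theta(u_1+u_3+\dots+u_\nu)=-\frac{r!}{2\,\nu!}\,\sigma(\gamma).$$
The last step uses $\sum u_i=0$. Substituting into (9) shows that $P=-2\,\nu!\,P_0/r!$ has the required property. ∎

### 3.4. Proof of Theorem 3.1

A polynomial cochain $Q$ defines a linear functional on chains by
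$$\widehat Q(\hbar^{t_0}x^{u_0}\otimes\dots\otimes\hbar^{t_j}x^{u_j})=\frac{\partial^{\,t_0+\dots+t_j}Q}{\partial h_0^{t_0}\cdots\partial h_j^{t_j}}\bigg|_{h=0}.$$
It vanishes in all large weights, so it is defined on infinite series. By Taylor's formula it is characterized by
$$\widehat Q(e^{h_0\hbar}x^{u_0}\otimes\dots\otimes e^{h_j\hbar}x^{u_j})=Q(\gamma).$$

Since $(u,h)\mapsto e^{h\hbar}x^u$ is multiplicative, this characterization has two consequences. First, $\widehat{bQ}=\widehat Q\circ b$. Second, if $f$ is $\sigma$ or $\operatorname{vol}$, and $a_i$ is a monomial of multidegree $u_i$, then
$$\widehat{\ell^{\,j}f}\,(a_0\otimes\dots\otimes a_\nu)=j!\;f(u_0,\dots,u_\nu)\;\tau_j(a_0\cdots a_\nu). \tag{10}$$

Faces preserve $\ell$, so multiplying Lemma 3.3 by $\ell^{2\nu}$ gives
$$\ell^{\,T}\sigma-(-2)^k\ell^{\,2\nu}\operatorname{vol}=b(\ell^{\,2\nu}P).$$
Evaluate both sides on the cycle $y$ of (8). The right side gives zero.

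By (10), only $y_{2\nu}$ contributes to the value of $\ell^{2\nu}\operatorname{vol}$ on $y$. The signed sum of the determinants in $y^\circ$ is $\nu!$. In $\iota y^\circ$ it is $-\nu!$, because $\nu$ is odd. Hence
$$\widehat{\ell^{\,T}\sigma}\,(y)=(-2)^k\,(2\nu)!\;\nu!\ne0. \tag{11}$$

Now reduce each tensor factor of $y$ modulo $A_T$. Only finitely many terms survive, and they form a cycle in Connes' complex of $N$. Let $Z\in N^{\otimes2k}$ be its image under the cyclic norm
$$\mathsf N(a_0\otimes\dots\otimes a_\nu)=\sum_{i=0}^\nu(-1)^i\,a_i\otimes\dots\otimes a_\nu\otimes a_0\otimes\dots\otimes a_{i-1}.$$

Condition (W1) holds by construction. Condition (W2) follows from the standard identity $b'\mathsf N=\mathsf Nb$ [17, §2.1], where $b'$ is $b$ without its last term. Finally, since $\tau_T$ is a trace,
$$\Phi\big(\mathsf N(a_0\otimes\dots\otimes a_\nu)\big)=\sum_{i=0}^\nu(-1)^i\theta(u_i)\,\tau_T(a_0\cdots a_\nu).$$
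By (10) and (11),
$$\Phi(Z)=\frac{(-2)^k\,(2\nu)!\;\nu!}{T!}\ne0 .$$
This is (W3). ∎

## 4. Proofs of the main theorems

**Proof of Theorem C.** Take $\mathfrak g=\mathfrak g_{k,L}(N,\varphi)$, with $(N,\varphi)$ as in Theorem 3.1. By (3), its class is at most $10k-6$. Since $m\le3kL$,
$$\dim\mathfrak g\le 9k^2L^2\,2^{9k-5}\le2^{10k}L^2 .$$
Theorem 2.1 gives the lower bound. ∎

**Proof of Theorem A.** Every Lie algebra of dimension $n$ has $\mu\ge\sqrt n$. This settles the lower bound for $c<100$.

Let $100\le c\le\log_2n$, and put $k=\lfloor c/20\rfloor$ and $L=\lfloor n^{1/4}\rfloor$. The algebra of Theorem C has class at most $c$ and dimension at most $2^{c/2}n^{1/2}\le n$. Add an abelian direct summand to obtain an algebra $\mathfrak h$ of dimension exactly $n$.

We have $k\ge(c-19)/20\ge0.0405\,c$. Since $n\ge2^{100}$, we also have $L\ge n^{0.249}$. So every representation of $\mathfrak h$ in characteristic zero that is nonzero on $z$ has dimension at least
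$$L^{k/2}\ge n^{c/200}. \tag{12}$$
Extending scalars to the given field completes the proof. ∎

**Proof of Theorem B.** We use the algebra $\mathfrak h$ just constructed, and the Mal'cev and Lazard correspondences [15, Chapters 9–10]. Note that $z\in[\mathfrak h,\mathfrak h]$. Otherwise a one-dimensional representation would contradict (12).

*Part 1.* Let $\Gamma\subset\exp\mathfrak h$ be generated by the exponentials of a basis. It is torsion-free nilpotent, of class at most $c$ and Hirsch length $n$. Let $\psi:\Gamma\to\mathrm{GL}_D(K)$ be faithful. We may assume that $K$ is algebraically closed.

After replacing $\Gamma$ by a subgroup of finite index, the Zariski closure of $\psi(\Gamma)$ is connected and nilpotent. It is therefore the direct product of a torus and a unipotent group. The unipotent component $\psi_u$ of $\psi$ is a homomorphism, and it agrees with $\psi$ on $[\Gamma,\Gamma]$.

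By the Mal'cev correspondence, $\psi_u$ comes from a representation $\rho:\mathfrak h\to\mathfrak{gl}_D(K)$. Since $z\in[\mathfrak h,\mathfrak h]$, we have $\exp(jz)\in[\Gamma,\Gamma]$ for some integer $j\ge1$. So $\rho(z)\neq0$, and (12) applies.

*Part 2.* Take a basis of $\mathfrak h$ containing $z$, and scale it so that the structure constants are integers. We keep the name $z$ for the scaled element. Let $\mathfrak h_{\mathbb Z}$ be the Lie ring spanned by this basis. Let $D$ be the largest integer less than $n^{c/200}$.

Consider the polynomial equations over $\mathbb Z$ which say that $\rho$ is a $D$-dimensional representation of $\mathfrak h_{\mathbb Z}$ and that $\operatorname{tr}(Y\rho(z))=1$ for an auxiliary matrix $Y$. By (12), they have no solution over $\overline{\mathbb Q}$. By the Nullstellensatz, they have no solution over any field of characteristic $p$, once $p$ is large.

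Take such a prime $p>\max(c,D)$, large enough that $\mathfrak h_{\mathbb Z}/p\mathfrak h_{\mathbb Z}$ is nonabelian. The group $G=\exp(\mathfrak h_{\mathbb Z}/p\mathfrak h_{\mathbb Z})$ has order $p^n$, exponent $p$ and class at most $c$. Suppose that $G$ embeds in $\mathrm{GL}_D(K)$.

If $\operatorname{char}K\ne p$, then over $\overline K$ the representation is a direct sum of irreducibles of $p$-power degree. Since $D<p$, all these degrees are 1. Then $G$ is abelian, a contradiction.

If $\operatorname{char}K=p$, then $G$ is conjugate to a group of unitriangular matrices. Since $p>\max(c,D)$, the Lazard correspondence gives an injective Lie ring homomorphism $\mathfrak h_{\mathbb Z}/p\mathfrak h_{\mathbb Z}\to\mathfrak{gl}_D(K)$. This yields a solution of the equations above, again a contradiction. ∎

**Proof of Theorem D.** Put $k=(p-1)/2$ and $N=x\,\mathbb F_p[x]/(x^p)$. Define $\varphi(x^i,x^j)=i$ if $i+j=p$, and $\varphi(x^i,x^j)=0$ otherwise. This satisfies (1).

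For $1\le i\le p-1$, let $Z_i\in N^{\otimes(p-1)}$ have $x^2$ in position $i$ and $x$ in all other positions. Put $Z=\sum_i(-1)^iZ_i$.

Rotation permutes the $Z_i$ cyclically, and $p-1$ is even, so (W1) holds. We have $Z=-b'(x^{\otimes p})$ and $(b')^2=0$, so (W2) holds. Finally,
$$\Phi(Z)=-2+\sum_{i=2}^{p-1}(-1)^i=-1 .$$
Since $(2k)!=(p-1)!\neq0$ in $\mathbb F_p$, Theorem 2.1 applies. With $L=4$ it gives the bound $2^{(p-1)/2}$. Here $m=3(p-1)$, so (3) gives $\dim\mathfrak g\le9p^3$. ∎

## 5. The polynomiality conjecture over $\mathbb C$

Let $\mathfrak l$ be a nilpotent Lie ring that is finitely generated as an abelian group. Let $R$ be a truncated valuation ring of length $d$, with ramification parameter $e$ and residue field of order $p^f$. Conjecture 1.2 of [3] predicts that, for large $p$,
$$m_{\mathbb C}\big(\exp(\mathfrak l\otimes R)\big)=f\sum_{j=0}^{e-1}g\big(p^{f(d-j)}\big).$$
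Here $g$ belongs to a finite list of polynomials determined by $\mathfrak l$, and the choice of $g$ depends only on $(p,f)$.

**Proposition 5.1.** *The conjecture fails when $\mathfrak l$ is the Lie ring of strictly upper triangular $3\times3$ matrices over $\mathbb Z[\varepsilon]/(\varepsilon^3)$.*

*Proof.* For $R=\mathbb F_p$, the faithful dimension is $p+p^2+p^3$, by [1, Theorem 1.1]. Since the list of polynomials is finite, the conjecture forces $g(X)=X+X^2+X^3$ for $f=1$ and all large $p$.

Now take $R=\mathbb Z_p[p^{1/3}]/(p)\cong\mathbb F_p[t]/(t^3)$, so that $d=e=3$ and $f=1$. The predicted value is $\sum_{a,b=1}^3p^{ab}$. The group is the Heisenberg group $\mathrm{Heis}_3(S)$ over $S=\mathbb F_p[t,\varepsilon]/(t^3,\varepsilon^3)$, and its centre is $S$.

Suppose a linear form $\lambda:S\to\mathbb F_p$ vanishes on an ideal $J$. Inducing a character from an abelian normal subgroup of index $|S/J|$ in $\mathrm{Heis}_3(S/J)$ gives a representation of dimension $|S/J|$ with central character $e^{2\pi i\lambda/p}$. If $\lambda$ runs through a basis of the dual space of $S$, the sum of these representations is faithful on the centre, hence faithful.

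For $1\le a,b\le3$, let $\lambda_{ab}$ extract the coefficient of $t^{a-1}\varepsilon^{b-1}$. It vanishes on the ideal $(t^a,\varepsilon^b)$, of index $p^{ab}$. Replace $\lambda_{22}$ by $\lambda_{13}+\lambda_{22}+\lambda_{31}$. We still have a basis, and the new form vanishes on the ideal $(t-\varepsilon)$, of index $p^3$. Therefore
$$m_{\mathbb C}(\mathrm{Heis}_3(S))\le\sum_{a,b=1}^3p^{ab}-p^4+p^3,$$
which is less than the predicted value. ∎

## 6. What remains open

Theorem A determines $\log\mu(n,c)$ up to a constant factor for $c\le\log_2n$. For unrestricted class, a gap remains between our lower bound $n^{\lfloor\log_2 n\rfloor/200}$ and Burde's upper bound $3\cdot2^n/\sqrt n$. Our proof needs $(2k)!$ to be invertible, so it does not decide whether a polynomial bound holds for Lie algebras over a fixed field of positive characteristic.

## References

1. M. Bardestani, K. Mallahi-Karai, H. Salmasian, *Minimal dimension of faithful representations for $p$-groups*, J. Group Theory 19 (2016).
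2. M. Bardestani, K. Mallahi-Karai, H. Salmasian, *Kirillov's orbit method and polynomiality of the faithful dimension of $p$-groups*, Compos. Math. 155 (2019); arXiv:1712.02019.
3. M. Bardestani, K. Mallahi-Karai, D. Rumiantsau, H. Salmasian, *Polynomiality of the faithful dimension for nilpotent groups over finite truncated valuation rings*, arXiv:2204.12412.
4. Y. Benoist, *Une nilvariété non affine*, J. Differential Geom. 41 (1995).
5. G. Birkhoff, *Representability of Lie algebras and Lie groups by matrices*, Ann. of Math. 38 (1937).
6. D. Burde, *Affine structures on nilmanifolds*, Internat. J. Math. 7 (1996).
7. D. Burde, *A refinement of Ado's theorem*, Arch. Math. 70 (1998).
8. D. Burde, F. Grunewald, *Modules for certain Lie algebras of maximal class*, J. Pure Appl. Algebra 99 (1995).
9. D. Burde, W. A. Moens, *Faithful Lie algebra modules and quotients of the universal enveloping algebra*, arXiv:1006.2062.
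10. D. Burghelea, *The cyclic homology of the group rings*, Comment. Math. Helv. 60 (1985).
11. L. Cagliero, N. Rojas, *Minimal faithful representations of the free 2-step nilpotent Lie algebra of the rank $r$*, arXiv:2006.04676.
12. W. de Graaf, *Constructing faithful matrix representations of Lie algebras*, Proc. ISSAC 1997.
13. S. A. Jennings, *The structure of the group ring of a $p$-group over a modular field*, Trans. Amer. Math. Soc. 50 (1941).
14. C. Kassel, J.-L. Loday, *Extensions centrales d'algèbres de Lie*, Ann. Inst. Fourier 32 (1982).
15. E. I. Khukhro, *$p$-Automorphisms of Finite $p$-Groups*, Cambridge University Press, 1998.
16. M. Kontsevich, *Intersection theory on the moduli space of curves and the matrix Airy function*, Comm. Math. Phys. 147 (1992).
17. J.-L. Loday, *Cyclic Homology*, 2nd ed., Springer, 1998.
18. J. Milnor, *On fundamental groups of complete affinely flat manifolds*, Adv. Math. 25 (1977).
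19. W. A. Moens, *Representing Lie algebras using approximations with nilpotent ideals*, J. Lie Theory 26 (2016); arXiv:1703.00338.
20. D. Quillen, *Algebra cochains and cyclic cohomology*, Publ. Math. IHÉS 68 (1988).
21. J. Tate, *Homology of Noetherian rings and local rings*, Illinois J. Math. 1 (1957).
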